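\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\GG}{\mathbb G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Spec}{\operatorname{Sp}}

\title[Observability for dispersive equations on tori]{A necessary and sufficient condition for the observability of dispersive equations on tori}
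\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the equation $i\partial_tu+P(D)u+Vu=0$ on the torus $\T^d$. The symbol $P$ is a Hermitian matrix of arbitrary order which is semialgebraic, or more generally definable in an o-minimal structure, and $V$ is analytic. No ellipticity, homogeneity or curvature is assumed. Each lattice on which the dispersion relation is asymptotically affine gives rise to a transport equation, and hence to a family of moving subtori. We prove that observability and exact controllability hold if and only if the control region meets all of them. This determines the minimal control time, and gives explicit criteria for non-elliptic and fractional Schr\"odinger equations and for anisotropic plates.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Let $\T^d=(\R/2\pi\Z)^d$ and $D=-i\partial_x$. Consider a dispersive equation with constant coefficients,
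$$ i\partial_tu+P(D)u=0,\qquad (t,x)\in\R\times\T^d. $$
Given a continuous function $b$ on $[0,T]\times\T^d$, the equation is called observable if all its solutions satisfy
$$ \|u(0)\|_{L^2}^2\leq C\int_0^T\|b(t)u(t)\|_{L^2}^2\,dt. $$
By duality \cite{Li}, this amounts to exact controllability by forces acting in $\{b\neq0\}$. The problem treated here is to read off from the dispersion relation $P$ which regions, and which times, have this property.

Two cases are classical, and the answers are very different. For waves, every ray must meet the control region \cite{RT,BLR,BG}. For the Schr\"odinger equation, any non-empty open set and any time suffice. This goes back to Haraux \cite{Ha}, Jaffard \cite{Ja} and Komornik \cite{Ko}, and rests on the theory of lacunary series of Kahane \cite{Ka}. Potentials and rough control regions were treated later in \cite{BZ,BBZ,AM,BuZh}.

The results for the Schr\"odinger equation depend on the convexity of $|\xi|^2$. Anantharaman, Fermanian-Kammerer and Maci\`a \cite{AFM} obtained semiclassical versions for general Hamiltonians under non-degeneracy assumptions such as a definite Hessian. They also showed by examples, among them $\xi_1^2-\xi_2^2$, that solutions may otherwise concentrate on subtori. Other equations have been handled one at a time, with varying outcomes. The linear KP-II equation on $\T^2$ is controllable from vertical strips but not from horizontal ones \cite{RS}. The linear Zakharov--Kuznetsov equation on $\T^2$ is observable from every open set once the modes independent of $x_1$ are removed \cite{CKP}. For $|\xi|^\alpha$ with $\alpha>1$ the condition on rays is sufficient \cite{Ma}, and for linearized gravity-capillary waves on $\T^2$ it is also necessary \cite{Zh}. To our knowledge, no necessary and sufficient condition was known for general polynomials $P$, or even for indefinite quadratic forms. We give one condition which applies to all these equations, and to systems.

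\subsection{Dispersive equations with definable symbols}
Fix an o-minimal structure on the real field \cite{vdD,DM}. \emph{Definable} means definable in this structure, with parameters. The reader may replace this word by \emph{semialgebraic} throughout. Larger structures allow symbols such as $|\xi|^\alpha$ with $\alpha$ irrational, or $((|\xi|+|\xi|^3)\tanh|\xi|)^{1/2}$.

For each $\xi\in\R^d$, let $\Pi(\xi)$ be an orthogonal projector on $\C^N$, and let $P(\xi)=\Pi(\xi)P(\xi)\Pi(\xi)$ be a Hermitian matrix. We assume only that $\Pi$ and $P$ are definable; they need not be continuous. The projector accounts for constraints, such as zero mean or zero divergence, and is the identity in most examples. Let $\Spec(\xi)$ be the set of eigenvalues of $P(\xi)$ on the range of $\Pi(\xi)$. Let $V$ be a real-analytic function on $\R\times\T^d$ with values in the complex $N\times N$ matrices. We study
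\begin{equation}\label{eq}
\begin{cases}
i\partial_tu+P(D)u+\Pi(D)(Vu)=0,\\
u|_{t=0}=u_0\in\mathcal H:=\Pi(D)L^2(\T^d;\C^N),
\end{cases}
\end{equation}
where $\mathcal H\neq\{0\}$. A linear change of variables preserves definability, so all flat tori are covered.

Let $b\in C([0,T]\times\T^d;\R)$, and let $B$ be a constant matrix with $N$ columns, which selects the observed components. The inequality in question is
\begin{equation}\label{obs}
\|u_0\|_{L^2}^2\leq C\int_0^T\|b(t)Bu(t)\|_{L^2}^2\,dt\qquad\text{for all }u_0\in\mathcal H,
\end{equation}
and the control region is $\cO=\{(t,x)\in(0,T)\times\T^d: b(t,x)\neq0\}$.

\subsection{Main results}
A subspace $E\subset\R^d$ is \emph{rational} if it is spanned by integer vectors. The image of $E^\perp$ in $\T^d$ is then a closed subtorus, which we also denote by $E^\perp$.

\begin{defn}\label{def:front}
Let $E$ be a rational subspace, possibly $\{0\}$, and let $v\in E$. We call $(E,v)$ a \emph{transport pair} if there are $\tau_n\in\R$ and $k_n\in\Z^d$ such that
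$$ \lim_{n\to\infty}\dist\big(\tau_n-v\cdot\gamma,\ \Spec(k_n+\gamma)\big)=0\qquad\text{for every }\gamma\in E\cap\Z^d. $$
The \emph{fronts} of this pair are the moving subtori
$$ \{(t,x)\in\R\times\T^d:\ x\in x_0+tv+E^\perp\},\qquad x_0\in\T^d. $$
\end{defn}

For $P=|\xi|$, the pairs $(\R^d,v)$ with $|v|=1$ are transport pairs, and their fronts are the rays. For $P=|\xi|^2$, the only front is $\R\times\T^d$. Our two conditions are the following.
\begin{itemize}
\item[(G)] Every front meets $\cO$.
\item[(K)] There are $T_1,C>0$ such that $\|u_0\|_{L^2}^2\leq C\int_0^{T_1}\|Bu(t)\|_{L^2(\T^d)}^2dt$ for all $u_0\in\mathcal H$.
\end{itemize}
Condition (G) does not involve $V$ or $B$. Condition (K) concerns observation on the whole torus, in a time as large as we like. It is obviously necessary for \eqref{obs}. It holds automatically when $B$ is injective, and in particular for scalar equations with $B=1$.

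\begin{thm}\label{thm:positive}
If \textup{(G)} and \textup{(K)} hold, then the observability inequality \eqref{obs} holds.
\end{thm}

Duality turns this into a control statement.

\begin{thm}\label{thm:control}
Assume \textup{(G)} and \textup{(K)}. For all $y_0,y_1\in\mathcal H$ there is $g\in L^2((0,T)\times\T^d)$ such that the solution of
$$ i\partial_ty+P(D)y+\Pi(D)(V^*y)=\Pi(D)(bB^*g),\qquad y|_{t=0}=y_0, $$
satisfies $y(T)=y_1$.
\end{thm}

The geometric condition cannot be weakened.

\begin{thm}\label{thm:negative}
If some front is disjoint from $\cO$, then there are solutions $u_n$ of \eqref{eq} with
$$ \|u_n(0)\|_{L^2}=1,\qquad \lim_{n\to\infty}\int_0^T\|b(t)u_n(t)\|_{L^2}^2\,dt=0. $$
For this statement it is enough that $V$ be continuous.
\end{thm}

Thus \eqref{obs} is equivalent to (G) and (K). Suppose now that $b=a(x)$, with $\omega=\{a\neq0\}$ non-empty, and set
$$ T_*(\omega)=\sup\{T>0:\ \text{some front is disjoint from }(0,T)\times\omega\}\in[0,\infty], $$
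with $\sup\emptyset=0$. Under (K), \emph{observability holds if and only if $T>T_*(\omega)$}. The endpoint is excluded because \eqref{obs} in time $T$ implies \eqref{obs} in a slightly shorter time. In many cases $T_*$ can be computed.

\begin{thm}\label{thm:examples}
Let $N=1$ and $\Pi=B=1$, and let $V$ be any analytic potential.
\begin{enumerate}
\item Let $P$ be definable, positively homogeneous of degree $2$, and $C^2$ outside the origin. Call a rational subspace $E$ \emph{degenerate} if, for some $\xi\neq0$,
$$ dP(\xi)|_E=0\quad\text{and}\quad d^2P(\xi)|_{E\times E}=0. $$
If $\omega$ meets every translate of $E^\perp$ for every degenerate $E$, then $T_*(\omega)=0$. Otherwise $T_*(\omega)=\infty$. For a real quadratic form of any signature, $E$ is degenerate if and only if $P|_E=0$.
\item Let $P$ be a real polynomial of degree $m\geq2$. If its leading form has no zero in $\Z^d\setminus\{0\}$, then $T_*(\omega)=0$ for every $\omega$. If $P$ has rational coefficients, then $(E,v)$ is a transport pair if and only if there is $k\in\Z^d$ with $P(k+\eta)=P(k)-v\cdot\eta$ for all $\eta\in E$.
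\item Let $P=|\xi|^\alpha$. For $1<\alpha<2$, $T_*(\omega)=0$ if $\omega$ meets every closed geodesic, and $T_*(\omega)=\infty$ otherwise. For $\alpha\geq2$, $T_*(\omega)=0$ for every $\omega$.
\item Let $d=2$ and $P=(\xi_1+\theta_1)(\xi_2+\theta_2)$, with $\theta_1,\theta_2\in\R\setminus\Z$. Let $l_j\geq 0$ be the length of the longest arc missed by the projection of $\omega$ on the $j$-th circle. Then
$$ T_*(\omega)=\max\Big\{\frac{l_1}{\dist(\theta_2,\Z)},\ \frac{l_2}{\dist(\theta_1,\Z)}\Big\}. $$
\end{enumerate}
\end{thm}

\begin{rem}\label{rem:plate}
Let $A$ be a positive definite quartic form. We show in Section \ref{sec:examples} that the energy of the anisotropic plate equation $\partial_t^2w+A(D)w=0$ is observed by $a\partial_tw$ exactly when the criterion in (1) holds for $\sqrt A$. For $A=|\xi|^4$ this is the theorem of Jaffard and Komornik. For $A=\xi_1^4+\xi_2^4$ on $\T^2$, the condition is that $\omega$ meet every horizontal and every vertical circle.
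\end{rem}

\begin{rem}
For the Laplacian, the works \cite{BZ,BBZ,AM,BuZh} allow much rougher potentials than ours. In the present generality this is impossible: Theorem \ref{thm:positive} fails for a real $C^\infty$ potential and $P=\xi_1^2-2\xi_2^2$. It also fails if $P$ is assumed real-analytic instead of definable. Both examples are given in the Appendix.
\end{rem}

\section{Reformulation of the problem and outline of the proofs}\label{sec:outline}

From now on, a \emph{symbol} is any pair $(\Pi,P)$ as above, definable or not. We identify it with its resolvent
$$ S(\tau,\xi)=(P(\xi)-\tau-i)^{-1}\Pi(\xi),\qquad(\tau,\xi)\in\R^{1+d}, $$
and we write $S_0$ for the symbol of \eqref{eq}. The operator norm of the resolvent is
\begin{equation}\label{norm}
\|S(\tau,\xi)\|=\big(1+\dist(\tau,\Spec(\xi))^2\big)^{-1/2}.
\end{equation}
Hence the characteristic set $\Sigma(S)=\{(\tau,\xi):\tau\in\Spec(\xi)\}$ is the set where $\|S\|=1$.

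Give the set of all symbols the topology of pointwise convergence on $\R^{1+d}$. For fixed $\xi$, the possible functions $S(\cdot,\xi)$ are $Q\operatorname{diag}((\mu_j-\cdot-i)^{-1})Q^*$, with $Q$ unitary and $\mu_j\in\R\cup\{\infty\}$. By Tychonoff's theorem, the space of symbols is therefore compact. The group $\GG=\R\times\Z^d$, dual to $\R\times\T^d$, acts on it by the homeomorphisms $S\mapsto S^\lambda=S(\cdot+\lambda)$.

This space is not metrizable. However, $S(\tau,k)=S(0,k)(1-\tau S(0,k))^{-1}$, so pointwise convergence \emph{on $\GG$} involves only countably many matrices. Consequently, a point in the closure of a set of symbols is the limit on $\GG$ of a sequence from that set. Likewise, a cluster point of a sequence is the limit on $\GG$ of a subsequence.

Let $W(S)$ be the largest linear subspace of $\R^{1+d}$ along which $S$ is translation invariant. Define
$$ \cX=\overline{\{S_0^\lambda:\lambda\in\GG\}},\qquad
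\cX_\infty(S)=\bigcap_{R>0}\overline{\{S^\lambda:\lambda\in\GG,\ \dist(\lambda,W(S))\geq R\}}. $$
These sets are closed and $\GG$-invariant. For $E$ rational and $v\in E$, let
$$ L(E,v)=\{(-v\cdot\gamma,\gamma):\gamma\in E\cap\Z^d\}\subset\GG. $$
By \eqref{norm} and compactness,
\begin{equation}\label{pair}
(E,v)\text{ is a transport pair}\iff L(E,v)\subset\Sigma(S)\text{ for some }S\in\cX.
\end{equation}

We normalize the measure of $\T^d$. We write $\widehat u(t,k)$ for the Fourier coefficients in $x$, and $\|u(t)\|_{\ell^p}$ for their $\ell^p$ norm. Let $\cB$ be the space of distributions on $\R\times\T^d$ such that
$$ \|u\|_J:=\sup_{k\in\Z^d}\|\widehat u(\cdot,k)\|_{L^\infty(J)}<\infty\qquad\text{for every compact interval }J. $$
Let $D_t=-i\partial_t$. We call $u\in\cB$ an \emph{$S$-solution with source} $f\in\cB$ if, in the sense of distributions in $t$,
\begin{equation}\label{Seq}
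S(\tau,k)\Big[(D_t-\tau-i)\widehat u(t,k)-\widehat{(Vu+f)}(t,k)\Big]=\widehat u(t,k)\qquad\text{for all }(\tau,k)\in\GG.
\end{equation}
This is equivalent to $u=\Pi(D)u$ and $D_tu=P(D)u+\Pi(D)(Vu+f)$, where $(\Pi,P)$ corresponds to $S$. If no source is mentioned, $f=0$. We say that $S$ is \emph{defective} if there is a non-zero $S$-solution with $Bu=0$ in $\cO$.

Theorem \ref{thm:positive} will be deduced from the following uniqueness statement.

\begin{thm}\label{thm:unique}
If \textup{(G)} and \textup{(K)} hold, then no element of $\cX$ is defective.
\end{thm}

Definability enters the proofs only through the next proposition, proved in Section \ref{sec:recurrence}.

\begin{prop}[Non-recurrence]\label{prop:rec}
For every $S\in\cX$ we have $S\notin\cX_\infty(S)$.
\end{prop}

\subsection{Outline of the proof of non-observability}
Let $(E,v)$ be a transport pair. Starting from \eqref{pair} and using Proposition \ref{prop:rec}, we find $S\in\cX$ which is invariant under $L(E,v)$. The corresponding equation commutes with multiplication by $g(x-tv)$, for any function $g$ constant along $E^\perp$. Its solutions can thus be cut off to an arbitrarily thin neighborhood of a front. Observability would pass from $S_0$ to $S$, so it fails if that front misses $\cO$.

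\subsection{Outline of the proof of observability}
Suppose that some element of $\cX$ is defective. Zorn's lemma and Proposition \ref{prop:rec} give a defective $S$ such that no element of $\cX_\infty(S)$ is defective. For this $S$, observation in $\cO$ controls all frequencies far from $W=W(S)$. On the remaining frequencies, derivatives along $W^\perp$ are bounded. It follows that a solution with $Bu=0$ in $\cO$ is analytic along $W^\perp$. The closures of the cosets of $W^\perp$ are fronts, so (G) gives $Bu=0$ everywhere, and (K) gives $u=0$.

Several ingredients are borrowed. Reducing an inequality to uniqueness for all weak limits of translates is Beurling's idea \cite{Be}, which also underlies the theory of limit operators \cite{RRS,LS}. The passage between $\ell^\infty$ and $\ell^2$ by slowly varying weights follows Sj\"ostrand \cite{Sj}. Regularity of invisible solutions is the first step of the compactness-uniqueness method of \cite{BLR}. Analyticity in time is derived from high-frequency estimates in \cite{HR,LL}, where only finitely many modes are left uncontrolled. The step specific to this paper is to use non-recurrence to select a limit equation whose directions of analyticity fill out a front.

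\section{Estimates for the limit equations}

Throughout, $I=[0,T]$. Multiplication by a smooth function $\psi(t,x)$ is bounded for the $\ell^p$ norms, uniformly for $t\in J$, with norm at most
$$ |\psi|_J:=\sum_{k}\sup_{t\in J}\|\widehat\psi(t,k)\|. $$
The Fourier coefficients of an $S$-solution are locally Lipschitz in $t$, and \eqref{Seq} is equivalent to
\begin{equation}\label{duhamel}
u(t)=U_S(t)u(0)+i\int_0^tU_S(t-s)(Vu+f)(s)\,ds,\qquad U_S(t)=e^{itP(D)}\Pi(D),
\end{equation}
read coefficient by coefficient. By iteration and Gronwall's lemma, the Cauchy problem is well posed for the $\ell^2$ and $\ell^\infty$ norms. For $0\in J$ and $p\in\{2,\infty\}$,
\begin{equation}\label{gronwall}
\sup_{t\in J}\|u(t)\|_{\ell^p}\leq C_J\Big(\|u(0)\|_{\ell^p}+\operatorname*{ess\,sup}_{t\in J}\|f(t)\|_{\ell^p}\Big),
\end{equation}
with $C_J$ independent of $S$. For $p=2$, continuity of $V$ is enough.

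For $\lambda=(\tau,k)\in\GG$, set
$$ m_S(u,\lambda)=|S(\lambda)\widehat u(0,k)|. $$
Decomposing $\widehat u(0,k)$ into at most $N$ orthogonal eigenvectors gives $|\widehat u(0,k)|\leq\sqrt N\sup_\tau m_S(u,(\tau,k))$. By \eqref{gronwall}, there is then $c_0>0$, independent of $S$, such that
\begin{equation}\label{basic}
2c_0\|u\|_I\leq\sup_{\lambda\in\GG}m_S(u,\lambda)+\|f\|_I.
\end{equation}

We will often use \emph{modulation}. Write $z=(t,x)$. If $u$ is an $S$-solution with source $f$ and $\lambda\in\GG$, then $e^{-i\lambda\cdot z}u$ is an $S^\lambda$-solution with source $e^{-i\lambda\cdot z}f$. All our norms are unchanged, and $m_{S^\lambda}(e^{-i\lambda\cdot z}u,0)=m_S(u,\lambda)$.

\begin{lem}\label{lem:compact}
Let $S_n\to S$ on $\GG$. Let $u_n$ be $S_n$-solutions with sources $f_n$, such that
$$ \|u_n\|_I\leq1,\qquad m_{S_n}(u_n,0)\geq c_0,\qquad\|f_n\|_I\to0. $$
Then a subsequence converges in $\mathcal D'((0,T)\times\T^d)$ to an $S$-solution $u$ with $\|u\|_I\leq1$ and $m_S(u,0)\geq c_0$.
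\end{lem}

\begin{proof}
Replace $f_n$ by $\mathbf 1_If_n$, keeping the same initial data. This does not change $u_n$ on $I$, and by \eqref{gronwall} the sequence $\|u_n\|_J$ is now bounded for every $J$. After a diagonal extraction, each Fourier coefficient converges weakly-$*$ in $L^\infty_{\rm loc}(\R)$. Thus $u_n\to u\in\cB$ and $Vu_n\to Vu$ as distributions, and $\|u\|_I\leq1$. We can pass to the limit in \eqref{Seq}, so $u$ is an $S$-solution.

Equation \eqref{Seq} also shows that the functions $t\mapsto S_n(0)\widehat u_n(t,0)$ are locally Lipschitz, uniformly in $n$. They therefore converge locally uniformly to $S(0)\widehat u(t,0)$. At $t=0$ this gives $m_S(u,0)\geq c_0$.
\end{proof}

Set $\|g\|_*=\sup_k\|\widehat g(\cdot,k)\|_{L^2(I)}$. In the next lemma, a supremum over the empty set is $0$.

\begin{lem}\label{lem:apriori}
Let $S$ be a symbol and let $\Lambda_n\subset\GG$, $n\geq1$. Assume that no cluster point of $(S^{\lambda_n})$ is defective, whenever $\lambda_n\in\GG\setminus\Lambda_n$ for all large $n$. Then there are $n\geq1$, $\chi\in C_c^\infty(\cO)$ and $C>0$ such that every $S$-solution $u$ with source $f$ satisfies
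\begin{equation}\label{apriori}
\|u\|_I\leq C\Big(\|\chi Bu\|_*+\sup_{\lambda\in\Lambda_n}m_S(u,\lambda)+\|f\|_I\Big).
\end{equation}
\end{lem}

\begin{proof}
Choose $\chi_n\in C_c^\infty(\cO)$ such that, on each compact subset of $\cO$, $\chi_n=1$ for large $n$. If the conclusion fails, there are $S$-solutions $u_n$ with sources $f_n$ such that $\|u_n\|_I=1$ and
$$ \|\chi_nBu_n\|_*+\sup_{\lambda\in\Lambda_n}m_S(u_n,\lambda)+\|f_n\|_I\leq1/n. $$
For large $n$, \eqref{basic} gives $\lambda_n\in\GG$ with $m_S(u_n,\lambda_n)\geq c_0$, and then $\lambda_n\notin\Lambda_n$. Let $S'$ be a cluster point of $(S^{\lambda_n})$, and pass to a subsequence converging to $S'$ on $\GG$. Lemma \ref{lem:compact}, applied to $e^{-i\lambda_n\cdot z}u_n$, gives a non-zero $S'$-solution $u$. Since $\chi_nBe^{-i\lambda_n\cdot z}u_n\to0$ as distributions, $Bu=0$ in $\cO$. Thus $S'$ is defective, a contradiction.
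\end{proof}

\begin{lem}\label{lem:inherit}
Let $V$ be continuous, and let $\beta$ be a bounded matrix-valued function on $[0,T']\times\T^d$. If
$$ \|u(0)\|_{L^2}^2\leq C\int_0^{T'}\|\beta u\|_{L^2}^2\,dt $$
holds for all $S_0$-solutions with $L^2$ data, then it holds for all $S$-solutions with $L^2$ data, for every $S\in\cX$.
\end{lem}

\begin{proof}
By modulation, the inequality holds for all translates of $S_0$. Let $S_n$ be translates converging to $S$ on $\GG$. Write $(\Pi_n,P_n)$ and $(\Pi,P)$ for the corresponding pairs, and $U_n=U_{S_n}$, $U=U_S$. Let $u$ be an $S$-solution with $L^2$ data, and let $u_n$ be the $S_n$-solution with data $\Pi_n(D)u(0)$. It suffices to show that $u_n\to u$ in $C([0,T'];L^2)$. By \eqref{duhamel},
$$ (u_n-u)(t)=r_n(t)+i\int_0^tU_n(t-s)V(u_n-u)(s)\,ds, $$
where
$$ r_n(t)=(U_n-U)(t)u(0)+i\int_0^t(U_n-U)(t-s)(Vu)(s)\,ds. $$

Fix $k$. Since the normal matrices $S_n(0,k)$ converge to $S(0,k)$, we can split $\Pi_n(k)=\Pi_n'+\Pi_n''$ into spectral projectors with the following properties: $\Pi_n'\to\Pi(k)$, $P_n(k)\Pi_n'\to P(k)$, and the eigenvalues of $P_n(k)$ on the range of $\Pi_n''$ tend to infinity in modulus. In particular $\Pi_n''\widehat u(0,k)\to0$. The contribution of $\Pi_n''$ to the integral tends to $0$, uniformly in $t$, by the Riemann--Lebesgue lemma. Hence $\sup_t|\widehat r_n(t,k)|\to0$.

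This supremum is at most $2|\widehat u(0,k)|+2\|\widehat{Vu}(\cdot,k)\|_{L^1(0,T')}$, which is square summable in $k$. So $r_n\to0$ in $C([0,T'];L^2)$, and Gronwall's lemma finishes the proof.
\end{proof}

\section{Non-recurrence of definable symbols}\label{sec:recurrence}

We use the following standard facts \cite{vdD,DM}.
\begin{itemize}
\item[(O1)] A definable set is a finite union of cells, which are connected definable $C^2$ submanifolds, and its dimension is the largest dimension of these cells. A definable subset of a cell, of the same dimension, has non-empty interior in the cell. If a definable set has $r$-dimensional fibers over each point of an $r$-dimensional base, it has dimension $2r$.
\item[(O2)] In a definable family of sets, the number of connected components is bounded.
\item[(O3)] Each point in the closure of a definable set is the limit of a definable curve in the set. A definable function on $(0,\infty)$ is $C^1$ and monotone near infinity.
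\end{itemize}
We also use the theorem of Marker and Steinhorn \cite{MS} that every type over an o-minimal expansion of the real field is definable. It reads as follows.
\begin{itemize}
\item[(O4)] If $X\subset\R^m\times\R^n$ is definable and $\cU$ is an ultrafilter on $\R^n$, then the set $\{y\in\R^m:\{\lambda:(y,\lambda)\in X\}\in\cU\}$ is definable.
\end{itemize}

The first lemma is a classical count of Vitushkin type; see \cite{YC}.

\begin{lem}\label{lem:grid}
Let $(X_\lambda)$ be a definable family of subsets of a closed cube $K$ of dimension $r$. There is a subdivision of $K$ into equal closed subcubes such that any $X_\lambda$ which contains no vertex of the subdivision is disjoint from at least one subcube.
\end{lem}

\begin{proof}
By (O2), the intersection of $X_\lambda$ with any affine subspace has at most $\nu$ components, for some fixed $\nu$. Divide $K$ into $q^r$ subcubes, and let $n_j$ be the number of closed $j$-dimensional faces which meet $X_\lambda$. Assume that $n_0=0$. If a $j$-face meets $X_\lambda$, then either one of its $(j-1)$-faces meets $X_\lambda$, or its relative interior contains a whole component of the intersection of $X_\lambda$ with its affine span. There are $\binom rj(q+1)^{r-j}$ such spans, so
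$$ n_j\leq2r\,n_{j-1}+\nu\binom rj(q+1)^{r-j},\qquad1\leq j\leq r. $$
Hence $n_r\leq C_{r,\nu}\,q^{r-1}$, which is less than $q^r$ for large $q$.
\end{proof}

The next lemma is the main point. Its second step adapts an observation of Peterzil and Steinhorn \cite{PS}: an unbounded definable curve is asymptotically invariant under a one-parameter group.

\begin{lem}\label{lem:rec}
Let $F:\R^n\to\R^m$ be definable. Assume that, for every finite set $A\subset\R^n$ and every $\epsilon>0$, the set
$$ \Omega(A,\epsilon)=\{\lambda\in\R^n:\ |F(\zeta+\lambda)-F(\zeta)|<\epsilon\ \text{ for all }\zeta\in A\} $$
is unbounded. Then there is a unit vector $e$ such that $F(\cdot+se)=F$ for all $s\in\R$.
\end{lem}

\begin{proof}
Let $\mathcal N$ be the family of the sets $\Omega(A,\epsilon)$. They are definable, and the intersection of two of them contains a third. Moreover,
\begin{equation}\label{shift}
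\text{if }\lambda\in\Omega\in\mathcal N,\text{ then }\Omega-\lambda\text{ contains a member of }\mathcal N.
\end{equation}
Indeed, $\Omega(A,\epsilon)-\lambda$ contains $\Omega(A+\lambda,\epsilon')$ for small $\epsilon'$.

Let $r$ be the least dimension of the sets $\Omega\cap\{|\lambda|>R\}$, for $\Omega\in\mathcal N$ and $R>0$. These sets are infinite, so $r\geq1$. Let $Z=\Omega_0\cap\{|\lambda|>R_0\}$ have dimension $r$. By the minimality of $r$, there is an ultrafilter $\cU$ on $\R^n$ which contains $\mathcal N$, the complement of every bounded set, and the complement of every definable set of dimension less than $r$. Decompose $Z$ into cells. One of them, say $M$, belongs to $\cU$, and it has dimension $r$.

\emph{Step 1: $M$ lies in an affine subspace of dimension $r$.}
For $\lambda\in M$, \eqref{shift} gives $Z-\lambda\in\cU$. Hence $M\cap(Z-\lambda)$ has dimension $r$. Let $M_1$ be any non-empty, relatively open, definable subset of $M$. By (O1), the set
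$$ \{(\lambda,\mu)\in M_1\times M:\ \lambda+\mu\in Z\} $$
has dimension $2r$. So there is a cell $M'$ of $Z$ such that $\lambda+\mu\in M'$ on a non-empty open subset of $M_1\times M$. On this subset the tangent spaces satisfy $T_\lambda M+T_\mu M\subset T_{\lambda+\mu}M'$. Since $\dim M'\leq r$, we get $T_\lambda M=T_\mu M$. Fixing $\mu$, we see that $\lambda\mapsto T_\lambda M$ is constant on a non-empty open subset of $M_1$.

As $M_1$ is arbitrary, this $C^1$ map has zero differential on a dense subset of $M$, and is therefore constant. Thus $M\subset c+H$ for a linear subspace $H$ of dimension $r$. The unit vector
$$ e=\lim_{\cU}\lambda/|\lambda| $$
belongs to $H$.

\emph{Step 2: $se\in\Omega-\Omega$ for all $\Omega\in\mathcal N$ and all $s\in\R$.}
The set $\Omega\cap M$ has dimension $r$, so it contains a closed $r$-dimensional cube $K\subset c+H$. Apply Lemma \ref{lem:grid} to
$$ X_\lambda=\{y\in K:\ y+\lambda\notin\Omega\}. $$
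For each vertex $y$ of the subdivision, $\Omega-y\in\cU$ by \eqref{shift}. Hence the set of those $\lambda$ for which $X_\lambda$ contains no vertex belongs to $\cU$. There are finitely many subcubes, so one of them, say $K'$, satisfies
$$ Y:=\{\lambda\in M:\ K'+\lambda\subset\Omega\}\in\cU. $$

The set $Y$ is definable, and $(0,e)$ lies in the closure of $\{(1/|\lambda|,\lambda/|\lambda|):\lambda\in Y\}$. By (O3), $Y$ contains a definable curve which tends to infinity in the direction $e$. Far out, this curve is $C^1$ and regular, and its unit tangent has a limit. Parametrize it by arc length as $\lambda(\sigma)$. Then $\lambda(\sigma)/\sigma$ tends to the limit of the unit tangent, which must therefore be $e$. It follows that
$$ \eta_\sigma:=\lambda(\sigma)+se-\lambda(\sigma+s)\longrightarrow0\quad\text{as }\sigma\to\infty,\qquad\eta_\sigma\in H. $$
Let $y_0$ be the center of $K'$. For large $\sigma$ we have $y_0+\eta_\sigma\in K'$. Then both $\mu=y_0+\lambda(\sigma)$ and $\mu+se=(y_0+\eta_\sigma)+\lambda(\sigma+s)$ belong to $\Omega$.

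\emph{Step 3: invariance.}
Fix $\zeta$, $s$ and $\epsilon$, and apply Step 2 to $\Omega=\Omega(\{\zeta,\zeta+se\},\epsilon)$. If $\mu$ and $\mu+se$ lie in $\Omega$, then $F(\zeta+se+\mu)$ is within $\epsilon$ of both $F(\zeta+se)$ and $F(\zeta)$. Since $\epsilon$ is arbitrary, $F(\zeta+se)=F(\zeta)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rec}]
Let $S\in\cX$. Then $S$ is the pointwise limit of $S_0(\cdot+\lambda)$ along some ultrafilter $\cU$ in the variable $\lambda$. By (O4), the set of triples $(\zeta,Q,\epsilon)$ such that
$$ \{\lambda:\|S_0(\zeta+\lambda)-Q\|<\epsilon\}\in\cU $$
is definable. We have $S(\zeta)=Q$ exactly when this holds for all $\epsilon>0$. So $S$ is definable.

Let $F$ be the restriction of $S$ to $W(S)^\perp$. If $S\in\cX_\infty(S)$, every neighborhood of $S$ contains translates $S^\lambda$ for which the projection of $\lambda$ on $W(S)^\perp$ is arbitrarily large. Then $F$ satisfies the hypothesis of Lemma \ref{lem:rec}, and $S$ is invariant along a line of $W(S)^\perp$. This contradicts the maximality of $W(S)$.
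\end{proof}

\section{Analyticity along the fronts}

We let $\R^{1+d}$ act on $\R\times\T^d$ by translations.

\begin{prop}\label{prop:analytic}
Let $S$ be a symbol such that no element of $\cX_\infty(S)$ is defective, and let $W=W(S)$. If $u$ is an $S$-solution and $Bu=0$ in $\cO$, then $Bu=0$ in $\cO+W^\perp$.
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:apriori} with $\Lambda_n=\{\lambda\in\GG:\dist(\lambda,W)\leq n\}$, and then \eqref{gronwall}. We obtain an integer $R$ and $\chi\in C_c^\infty(\cO)$ with the following property. If $y$ is an $S$-solution with source $f$ and $\chi By=0$, then for every compact interval $J\supset I$,
\begin{equation}\label{far}
\|y\|_J\leq C_J\Big(\sup_{\lambda\in\Lambda_R}m_S(y,\lambda)+\|f\|_J\Big).
\end{equation}
Fix a unit vector $w=(w_0,w')\in W^\perp$, and set $D_w=w_0D_t+w'\cdot D$.

\emph{Step 1: frequencies near $W$.}
Let $y$ be an $S$-solution with source $f$, and let $\lambda=(\tau,k)\in\Lambda_R$. On the $k$-th Fourier coefficient, $D_w$ acts as $w_0(D_t-\tau-i)+w\cdot\lambda+iw_0$. So \eqref{Seq} gives, at the frequency $k$,
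$$ S(\lambda)\widehat{D_wy}=w_0\widehat y+w_0S(\lambda)\widehat{(Vy+f)}+(w\cdot\lambda+iw_0)S(\lambda)\widehat y. $$
Since $|w\cdot\lambda|\leq R$ and $\|S\|\leq1$, we have
\begin{equation}\label{near}
|S(\lambda)\widehat{D_wy}(t,k)|\leq C_J\big(\|y\|_J+\|f\|_J\big)
\end{equation}
for almost every $t\in J$, uniformly in $\lambda\in\Lambda_R$. This holds for every $t\in J$ if the left side is continuous, as it is when $w_0=0$.

\emph{Step 2: one derivative.}
Assume in addition that $By=0$ in $\cO$ and that $D_wf\in\cB$. Let $\delta_hy=(ih)^{-1}(y(\cdot+hw)-y)$. This is an $S$-solution with source $\delta_hf+(\delta_hV)\,y(\cdot+hw)$, and each norm $\|\cdot\|_J$ of the source stays bounded as $h\to0$. For small $h$ we have $\chi B\delta_hy=0$. Moreover,
$$ \widehat{\delta_hy}(0,k)=\frac1h\int_0^he^{isw'\cdot k}\,\widehat{D_wy}(sw_0,k)\,ds, $$
so \eqref{near} bounds $m_S(\delta_hy,\lambda)$ uniformly for $\lambda\in\Lambda_R$ and small $h$. By \eqref{far}, $\|\delta_hy\|_J$ is bounded for every $J$.

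Letting $h\to0$, we find that $D_wy\in\cB$, and that $D_wy$ is an $S$-solution with source $f'=D_wf+(D_wV)y$. It satisfies $BD_wy=0$ in $\cO$. Now \eqref{far} and \eqref{near} give
\begin{equation}\label{oneder}
\|D_wy\|_J\leq C_J\big(\|y\|_J+\|f\|_J+\|f'\|_J\big),\qquad J\supset I,
\end{equation}
with $C_J$ independent of $y$ and $f$.

\emph{Step 3: all derivatives.}
By induction, Step 2 shows that $D_w^nu\in\cB$ for all $n$, and that it is an $S$-solution with source
$$ f_n=\sum_{j=1}^n\binom nj(D_w^jV)\,D_w^{n-j}u. $$
The induction is legitimate because $D_wf_n$ involves only $u,\dots,D_w^nu$.

Fix $J\supset I$. Since $V$ is analytic, there is $A\geq1$ with $|D_w^jV|_J\leq A^jj!$ for all $j\geq1$. Set $M_n=\|D_w^nu\|_J/n!$. Then $\|f_n\|_J/n!\leq\sum_{j=1}^nA^jM_{n-j}$, and \eqref{oneder} applied to $y=D_w^{n-1}u$ gives
$$ M_n\leq C\sum_{j=1}^nA^jM_{n-j},\qquad n\geq1, $$
with $C$ independent of $n$. By induction, $M_n\leq M_0((C+1)A)^n$.

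Let $\varphi\in C_c^\infty(\cO)$. These bounds, valid for every $J$, show that $s\mapsto\langle Bu(\cdot+sw),\varphi\rangle$ is real-analytic on $\R$. It vanishes for small $s$, hence for all $s$. Thus $Bu=0$ in $\cO+sw$ for all $s\in\R$ and all unit vectors $w\in W^\perp$.
\end{proof}

\begin{lem}\label{lem:geometry}
Assume \textup{(G)}. If $S\in\cX$ has a non-zero solution, then $\cO+W(S)^\perp=\R\times\T^d$.
\end{lem}

\begin{proof}
Write $W=W(S)$. Since there is a non-zero solution, $\Sigma(S)$ contains a point $\lambda_0\in\GG$. Then $W\subset\Sigma(S^{\lambda_0})$. A characteristic set contains at most $N$ points above each $\xi$, so $W$ is the graph of a linear form on a subspace $W'\subset\R^d$. Let $E$ be the span of $W'\cap\Z^d$, and write this linear form on $E$ as $\xi\mapsto-v\cdot\xi$, with $v\in E$. Then $W\cap\GG=L(E,v)$, and $(E,v)$ is a transport pair by \eqref{pair}.

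The characters of $\R\times\T^d$ which are trivial on $W^\perp$ are the elements of $W\cap\GG$. By Pontryagin duality, the closure of the image of $W^\perp$ in $\R\times\T^d$ is
$$ \{(t,x):\ e^{i\gamma\cdot(x-tv)}=1\text{ for all }\gamma\in E\cap\Z^d\}=\{(t,x):\ x\in tv+E^\perp\}. $$
Hence each coset $z+W^\perp$ is dense in a front. By (G), it meets the open set $\cO$.
\end{proof}

\section{Compactness argument and the proof of observability}

To pass between $\ell^\infty$ and $\ell^2$, we use the square summable weights
$$ \rho_j(k)=(1+\epsilon|k-j|)^{-d},\qquad j\in\Z^d,\quad0<\epsilon\leq1. $$
From $\rho_j(k)/\rho_j(k')\leq(1+\epsilon|k-k'|)^d$ and the symmetric inequality, we get
$$ |\rho_j(k)-\rho_j(k')|\leq\epsilon(1+|k-k'|)^d\rho_j(k'). $$
Young's inequality then gives, for smooth $\psi$, $t\in J$ and $p\in\{2,\infty\}$,
\begin{equation}\label{commutator}
\big\|[\rho_j(D),\psi]u(t)\big\|_{\ell^p}\leq C_{\psi,J}\,\epsilon\,\|\rho_j(D)u(t)\|_{\ell^p},
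\end{equation}
uniformly in $j$ and $\epsilon$. If $u$ is an $S$-solution, then $\rho_j(D)u$ is an $S$-solution with source $[\rho_j(D),V]u$.

\begin{lem}\label{lem:K}
Assume \textup{(K)}. If $S\in\cX$ and $u$ is an $S$-solution with $Bu=0$ on $\R\times\T^d$, then $u=0$.
\end{lem}

\begin{proof}
Let $y=\rho_0(D)u$. Since $\rho_0\in\ell^2$, the quantity $M=\sup_{[0,T_1]}\|y(t)\|_{L^2}$ is finite. Let $\tilde y$ be the $S$-solution without source and with data $y(0)$. By \eqref{gronwall} and \eqref{commutator}, $\sup_{[0,T_1]}\|y-\tilde y\|_{L^2}\leq C\epsilon M$. By Lemma \ref{lem:inherit}, the inequality in (K) applies to $\tilde y$. Since $By=0$, it gives $\|y(0)\|_{L^2}\leq C\epsilon M$. Using \eqref{gronwall} again, we get $M\leq C\epsilon M$, with $C$ independent of $\epsilon$. For small $\epsilon$ this forces $y(0)=0$, and so $u=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
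Let $\cF$ be the set of those $S\in\cX$ which have a solution $u$ with
$$ Bu=0\text{ in }\cO,\qquad\|u\|_I\leq1,\qquad m_S(u,0)\geq c_0. $$
By Lemma \ref{lem:compact}, $\cF$ is closed, hence compact. By \eqref{basic} and modulation, every defective element of $\cX$ has a translate in $\cF$. It is therefore enough to show that $\cF$ is empty.

Suppose it is not. Consider the closed $\GG$-invariant subsets of $\cX$ which meet $\cF$. By compactness, the intersection of a chain of such sets still meets $\cF$. By Zorn's lemma there is a minimal one, say $\cY$. Pick $S\in\cY\cap\cF$. The set $\cX_\infty(S)$ is closed, invariant and contained in $\cY$. By Proposition \ref{prop:rec}, it is not all of $\cY$. By minimality it does not meet $\cF$, and so none of its elements is defective.

Let $u$ be a non-zero $S$-solution with $Bu=0$ in $\cO$. Proposition \ref{prop:analytic} and Lemma \ref{lem:geometry} give $Bu=0$ on $\R\times\T^d$. Lemma \ref{lem:K} then gives $u=0$, a contradiction.
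\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:positive}]
By Theorem \ref{thm:unique}, Lemma \ref{lem:apriori} applies to $S_0$ with $\Lambda_n=\emptyset$. Let $u$ solve \eqref{eq}, and apply \eqref{apriori} to $\rho_j(D)u$. Using \eqref{commutator} with $\psi=V$ and $\psi=\chi B$, we obtain
$$ \|\rho_j(D)u\|_I\leq C\|\rho_j(D)(\chi Bu)\|_*+C\epsilon\|\rho_j(D)u\|_I, $$
with $C$ independent of $j$ and $\epsilon$. Fix $\epsilon$ so small that the last term can be absorbed. Since $\rho_j(j)=1$,
$$ |\widehat u_0(j)|^2\leq C\sum_{k\in\Z^d}\rho_j(k)^2\,\|\widehat{\chi Bu}(\cdot,k)\|_{L^2(I)}^2. $$
Summing over $j$ gives $\|u_0\|_{L^2}^2\leq C\|\rho_0\|_{\ell^2}^2\|\chi Bu\|_{L^2(I\times\T^d)}^2$. Finally $|\chi|\leq C|b|$, because $\chi$ has compact support in $\cO$. This proves \eqref{obs}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:control}]
Subtracting the uncontrolled solution with final value $y_1$, we may assume that $y_1=0$. For $u$ solving \eqref{eq}, Duhamel's formula gives
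$$ (y(T),u(T))_{L^2}=(y_0,u_0)_{L^2}-i\int_0^T(g,bBu)_{L^2}\,dt. $$
By \eqref{obs} and the Riesz representation theorem, there is $g\in L^2$ for which the right side vanishes for all $u_0\in\mathcal H$. Since $u(T)$ ranges over $\mathcal H$, we get $y(T)=0$.
\end{proof}

\section{Failure of observability when a front is missed}

\begin{proof}[Proof of Theorem \ref{thm:negative}]
Let $(E,v)$ be a transport pair whose front $\{x\in x_0+tv+E^\perp\}$ is disjoint from $\cO$. By continuity, $b$ vanishes on this front for $0\leq t\leq T$. Write $L=L(E,v)$.

We first find a limit symbol which is invariant under $L$. The set $\{S\in\cX:L\subset\Sigma(S)\}$ is non-empty by \eqref{pair}, closed by \eqref{norm}, and $L$-invariant. Let $\cY$ be a minimal non-empty closed $L$-invariant subset of it, and let $S\in\cY$. Suppose that some $\lambda\in L$ is not in $W(S)$. Then the cluster points of $(S^{n\lambda})_{n\geq1}$ lie in $\cY\cap\cX_\infty(S)$. This set is closed, $L$-invariant and non-empty, so it equals $\cY$. This contradicts Proposition \ref{prop:rec}. Hence $S^\lambda=S$ for all $\lambda\in L$.

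By modulation, multiplication by $e^{i\gamma\cdot(x-tv)}$ now preserves $S$-solutions, for each $\gamma\in E\cap\Z^d$. Since $0\in\Sigma(S)$, there is an $S$-solution $u$ whose initial value is a constant unit vector of $\C^N$. For $\delta>0$, choose $g_\delta\in C^\infty(\T^d)$ with $\|g_\delta\|_{L^2}=1$, invariant under $E^\perp$, and supported within distance $\delta$ of $x_0+E^\perp$. Its Fourier series converges absolutely and has its frequencies in $E\cap\Z^d$. Therefore
$$ u_\delta(t,x)=g_\delta(x-tv)\,u(t,x) $$
is an $S$-solution with $\|u_\delta(0)\|_{L^2}=1$. By \eqref{gronwall} and the uniform continuity of $b$,
$$ \int_0^T\|bu_\delta\|_{L^2}^2\,dt\leq C\sup\big\{|b(t,x)|^2:\ t\in I,\ \dist(x,x_0+tv+E^\perp)\leq\delta\big\}\longrightarrow0 $$
as $\delta\to0$. So the inequality of Lemma \ref{lem:inherit}, with $\beta=b$ and $T'=T$, fails for $S$ whatever the constant. By that lemma it also fails for $S_0$, which is the assertion.
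\end{proof}

\section{Computation of the fronts}\label{sec:examples}

If $E\neq\{0\}$, we may assume in Definition \ref{def:front} that $|k_n|\to\infty$. Otherwise, along a subsequence, $k_n=k$ and $\tau_n\to\tau$. Then $\tau-v\cdot\gamma\in\Spec(k+\gamma)$ for all $\gamma\in E\cap\Z^d$, and we can use instead the sequence $(\tau-nv\cdot\gamma_0,k+n\gamma_0)$, with $0\neq\gamma_0\in E\cap\Z^d$. When $N=1$ and $\Pi=1$, the definition reads
\begin{equation}\label{scalar}
P(k_n+\gamma)-P(k_n)\longrightarrow-v\cdot\gamma\qquad\text{for all }\gamma\in E\cap\Z^d.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:examples}]
(1) If $|k_n|\to\infty$ and $k_n/|k_n|\to\xi$, then Taylor's formula and homogeneity give
\begin{equation}\label{taylor}
P(k_n+\gamma)-P(k_n)=dP(k_n)\gamma+\tfrac12d^2P(\xi)(\gamma,\gamma)+o(1).
\end{equation}
Let $(E,v)$ be a transport pair with $E\neq\{0\}$, and extract such a subsequence. Compare the even and odd parts in $\gamma$ of \eqref{scalar} and \eqref{taylor}. We find that $d^2P(\xi)$ vanishes on $E\times E$, and that $dP(k_n)|_E$ is bounded. Dividing by $|k_n|$ gives $dP(\xi)|_E=0$. So $E$ is degenerate.

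Conversely, let $E$ be degenerate at a unit vector $\xi$. By Dirichlet's approximation theorem, there are $s_n\to\infty$ and $k_n\in\Z^d$ with $k_n-s_n\xi\to0$. Since $d^2P$ is bounded, $dP(k_n)=s_ndP(\xi)+o(1)$. By \eqref{taylor}, $(E,0)$ is a transport pair.

Hence, if $\omega$ misses a translate of $E^\perp$ with $E$ degenerate, a stationary front avoids $\omega$ at all times. Otherwise every front meets $\omega$ at every time. For a quadratic form, degeneracy implies $P|_E=0$, and the converse follows by taking $\xi\in E\setminus\{0\}$.

(2) Let $P_m$ be the leading form. The $m$-th finite difference of $j\mapsto P(k_n+j\gamma)$ equals $m!\,P_m(\gamma)$. So \eqref{scalar} forces $P_m=0$ on $E\cap\Z^d$, and the first assertion follows.

If $P$ has rational coefficients, the left side of \eqref{scalar} lies in $q^{-1}\Z$ for a fixed integer $q$. For each $\gamma$ it is therefore eventually equal to $-v\cdot\gamma$. A polynomial of degree at most $m$ on $E$ is determined by its values on a fixed finite subset of $E\cap\Z^d$. Thus $k=k_n$ has the stated property for large $n$. The converse is clear.

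(3) Let $1<\alpha<2$ and $\gamma_0\in\Z^d\setminus\{0\}$. For $\gamma\perp\gamma_0$ we have $|n\gamma_0+\gamma|^\alpha-|n\gamma_0|^\alpha=O(n^{\alpha-2})$. Hence $(\gamma_0^\perp,0)$ is a transport pair, and every closed geodesic is a stationary front. The space $E=\R^d$ does not occur, because $\max_j|P(k+e_j)-P(k)|\to\infty$ as $|k|\to\infty$, where $(e_j)$ is the canonical basis. For any other rational $E$, each translate of $E^\perp$ contains a closed geodesic. This proves the first assertion.

For $\alpha\geq2$ and $\gamma\neq0$, the second difference $P(k+\gamma)+P(k-\gamma)-2P(k)$ is bounded below by a positive constant for large $k$. So only $E=\{0\}$ occurs.

(4) As in (2), $\gamma_1\gamma_2=0$ on $E\cap\Z^d$. So $E$ is $\{0\}$ or a coordinate axis. By \eqref{scalar}, the fronts other than $\R\times\T^2$ are the moving circles
$$ \{x_1=c-(n+\theta_2)t\}\quad\text{and}\quad\{x_2=c-(n+\theta_1)t\},\qquad n\in\Z,\ c\in\T. $$
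The longest time for which a circle of the first kind can avoid $\omega$ is $l_1/|n+\theta_2|$, and similarly for the second kind. Taking the maximum over $n$ gives the formula.
\end{proof}

We next justify Remark \ref{rem:plate}. Let $p=\sqrt A$ and $u=(p(D)w,D_tw)$. Then $\|u\|_{L^2}^2$ is the energy of the plate, and $u$ solves \eqref{eq} with $V=0$ and
$$ P=\begin{pmatrix}0&p\\p&0\end{pmatrix},\qquad B=\begin{pmatrix}0&1\end{pmatrix}. $$
Here $\Pi(\xi)$ is the identity for $\xi\neq0$, and $\Pi(0)$ is the projector on the second component. For $k\neq0$ we have $\widehat u(t,k)=c_+e^{itp(k)}(1,1)+c_-e^{-itp(k)}(1,-1)$, and
$$ \int_0^{T_1}|B\widehat u(t,k)|^2dt\geq\Big(T_1-\frac1{p(k)}\Big)\big(|c_+|^2+|c_-|^2\big). $$
So (K) holds. The two branches $\pm p(k)$ move apart as $|k|\to\infty$, so the transport pairs of the system are those of $p$ together with those of $-p$. Both symbols have the same degenerate subspaces, and the proof of (1) applies.

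\begin{rem}
The arithmetic in Definition \ref{def:front} cannot be avoided. Let $f(\xi)$ be a polynomial with integer coefficients, and let $P(\xi,\eta)=\eta^2f(\xi)+|\xi|^{2m}$, with $\eta\in\R$ and $2m>\deg f+2$. By Theorem \ref{thm:examples}(2), there is a transport pair with $E\neq\{0\}$ if and only if $f$ has an integer zero, and its fronts are then stationary. By the negative solution of Hilbert's tenth problem \cite{Mat}, no algorithm decides, given an integer polynomial $P$, whether $e^{itP(D)}$ is observable from every non-empty open set.
\end{rem}

\appendix

\section{Non-observability for smooth potentials and for non-definable symbols}

\begin{prop}
Let $P=\xi_1^2-2\xi_2^2$, for which the only front is $\R\times\T^2$. There is a real potential $V\in C^\infty(\T^2)$ such that \eqref{eq} has a non-zero stationary solution which vanishes on a non-empty open set.
\end{prop}

\begin{proof}
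The statement on fronts follows from the proof of Theorem \ref{thm:examples}(2), since $\sqrt2$ is irrational. Near the origin, use the coordinates $y_\pm=\sqrt2x_1\pm x_2$. The operator $P(D)$ annihilates every function of $y_+$ alone or of $y_-$ alone. Let $\delta>0$ be small, and let $f\in C^\infty(\R)$ vanish on $[-\delta,\delta]$ and be positive elsewhere. Choose $\phi\in C^\infty(\T^2)$ equal to $f(y_+)+f(y_-)$ near $Q=\{|y_+|\leq\delta,\ |y_-|\leq\delta\}$, and positive outside $Q$. Then $P(D)\phi=0$ near $Q$. Hence $V=-P(D)\phi/\phi$, extended by zero to $Q$, is smooth and real. We have $P(D)\phi+V\phi=0$, and $\phi=0$ on $Q$.
\end{proof}

Finally, let $d=1$, $V=0$ and $P(\xi)=\cos\pi\xi$. By \eqref{scalar}, the only front is $\R\times\T$. But $P(D)$ is the translation by $\pi$, so
$$ e^{itP(D)}u_0(x)=u_0(x)\cos t+iu_0(x+\pi)\sin t. $$
If $u_0$ is supported in a short arc, the solution stays in two short arcs for all time. Thus (G) does not imply observability for this real-analytic symbol.

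\end{document}
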